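\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\LL{\mathbb{L}}
\newcommand\Prb{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\eps{\varepsilon}
\newcommand\intr{\operatorname{int}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\title{Conformal invariance from scale and rotation invariance in planar percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A local change to a lattice, such as an essential enhancement, moves the critical
probability but is believed not to change the critical behaviour. In two dimensions the
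scaling limit should always be conformally invariant and obey Cardy's formula. This belief
goes back to Polyakov's proposal of 1970 that scale invariance, rotation invariance and
locality together force conformal invariance. We prove this implication for independent
percolation on every periodic planar lattice with the box-crossing property, using no
self-duality or exact solvability. For critical site percolation on $\Z^2$, for example,
if the joint crossing probabilities converge at all as the lattice is rescaled and
rotated, then the limit is conformally invariant and Cardy's formula holds. Whether they
do converge remains open.
\end{abstract}

\section{Introduction}

By a \emph{percolation model} we mean a doubly periodic tiling of the plane by polygons,
at most three of which meet at any point, together with a periodic assignment of
probabilities to the tiles. The tiles are independently \emph{open} with these
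probabilities, and the remaining tiles are \emph{closed}. Since the probabilities $0$ and
$1$ are allowed, this includes site and bond percolation on any planar lattice;
see~\cite{SS}. A model has the \emph{box-crossing property} if there is a $c>0$ such that
every large axis-parallel $3n$ by $n$ or $n$ by $3n$ rectangle is crossed the long way by
an open path with probability at least $c$, and likewise by a closed path. This is the
usual quantitative form of criticality. It holds at the critical point for models with
the symmetries of $\Z^2$, including site percolation on $\Z^2$ itself~\cite{Kesten,KST}.

An \emph{enhancement} is a local rule for adding connections to a model. For instance, in
site percolation on $\Z^2$ we might give each face, with some probability, an extra open
site joined to its four corners. Aizenman and Grimmett~\cite{AG} introduced a method,
based on comparing numbers of pivotal sites, for showing that such changes strictly lower
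the critical probability. Balister, Bollob\'as and Riordan~\cite{BBR} found a gap in
their argument and repaired it for several lattices. The complementary question is
whether anything \emph{other} than the critical probability is affected.
Camia~\cite{Camia} showed that a monotone enhancement that does not move the critical
point does not alter the scaling limit either. For changes that do move it, this is the
problem of universality.

A \emph{quad} $Q$ is a homeomorphic copy of the square $[0,1]^2$ in $\C$, and its
\emph{ends} are the images of the two vertical sides. It is \emph{crossed} if it contains
an open path joining its ends. For $\lambda\in\C\setminus\{0\}$ let
\[
 \pi_\lambda(Q_1,\dots,Q_k)=\Prb(\lambda Q_1,\dots,\lambda Q_k\hbox{ are all crossed}).
\]
We call a function $\pi$ of finite families of quads \emph{conformally invariant} if
$\pi(fQ_1,\dots,fQ_k)=\pi(Q_1,\dots,Q_k)$ whenever $f$ is injective and holomorphic on an
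open set containing the $Q_i$. We say that it obeys \emph{Cardy's formula}~\cite{Cardy} if
\begin{equation}\label{cardy}
 \pi(Q)=\frac{\int_0^u (t(1-t))^{-2/3}\,dt}{\int_0^1 (t(1-t))^{-2/3}\,dt}
\end{equation}
whenever $Q$ is conformally equivalent to the upper half-plane with ends $[0,u]$ and
$[1,\infty]$. The universality hypothesis of Langlands, Pouliot and
Saint-Aubin~\cite{LPS} may be put as follows.

\begin{conjecture}\label{cmain}
Consider a percolation model with the box-crossing property. After a suitable linear map
has been applied to the tiling,

(i) $\pi_\lambda$ converges pointwise to a limit $\pi$ as $|\lambda|\to\infty$,

(ii) $\pi$ is conformally invariant, and

(iii) $\pi$ obeys Cardy's formula.
\end{conjecture}

Smirnov~\cite{Smirnov} proved Cardy's formula for site percolation on the triangular
lattice. Recent preprints announce it for Voronoi percolation~\cite{OpenAI} and for bond
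percolation on $\Z^2$ (see the account in~\cite{ARPS}). Invariance under rotations is
known for bond percolation on $\Z^2$ and related lattices~\cite{DKKMO,HM}. All these
models are self-dual or exactly solvable. Site percolation on $\Z^2$ is not self-dual,
and no exact solution is known. Beffara~\cite{Beffara} discusses the obstacles to
extending Smirnov's proof.

Our aim is to show that (i) is the whole content of the conjecture.

\begin{theorem}\label{thmain}
For every percolation model with the box-crossing property, assertion (i) of
Conjecture~\ref{cmain} implies assertions (ii) and (iii).
\end{theorem}

Note that (i) says only that there is a limit as $\lambda\to\infty$ through positive real
values, and that this limit is unchanged by rotations. Thus two models satisfying (i)
have the same limiting crossing probabilities, however different their lattices and
critical points may be.

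In fact one subsequence is enough. By a \emph{scaling limit} of a model we mean a limit
of $\pi_\lambda$ along some sequence of positive reals tending to infinity. Such limits
exist by compactness~\cite{SS}, and are translation invariant.
Theorem~\ref{thmain} is an immediate consequence of the following result.

\begin{theorem}\label{thsub}
If a scaling limit of a percolation model with the box-crossing property is invariant
under dilations and rotations, then it is conformally invariant and obeys Cardy's formula.
\end{theorem}

The idea that these two symmetries should imply the third is due to
Polyakov~\cite{Polyakov}. The standard argument for it in two
dimensions~\cite{Polchinski} assumes unitarity, which percolation lacks. The closest
rigorous result we know is that of Benjamini and Schramm~\cite{BS}. They showed that
Voronoi percolation is asymptotically unaffected by a conformal change of metric when the
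point process is kept fixed, and left invariance under a change of density as a
conjecture. Our main external tool is the factorization theorem of Schramm and
Smirnov~\cite{SS}. We stress that we do not prove (i) for any model.

In Section~\ref{sec_arg} we give a short heuristic argument for Theorem~\ref{thsub},
point out two difficulties with it, and state the lemmas that deal with the first. In
Section~\ref{sec_reduce} we state an estimate (Lemma~\ref{lip}) that deals with the
second, and deduce conformal invariance. The lemmas are proved in
Sections~\ref{sec_lemmas} and~\ref{sec_lip}, and Cardy's formula in
Section~\ref{sec_cardy}. Section~\ref{sec_further} contains some remarks on other models.

\section{The heuristic argument}\label{sec_arg}

Approximate a conformal map $f$ by a map that is affine on each triangle of a grid of
mesh $s$. Each affine piece is a similarity composed with a strain of size $O(s)$. The
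similarities should make no difference, so we try to remove the strains, one grid square
at a time. There are $O(s^{-2})$ squares. As in~\cite{AG}, a change in one square matters
only if that square is pivotal, and this has probability $O(s^{1+\beta})$ for some
$\beta>0$. If a strain of size $s$ changes the connection probabilities across a square
by $O(s)$, then the total change is $O(s^{-2}\cdot s^{1+\beta}\cdot s)=o(1)$. A physicist
would say that the bound on pivotal probabilities rules out a virial current;
compare~\cite{DTW}.

The first difficulty is that, part of the way through this process, the triangles no
longer fit together. Two neighbouring triangles may disagree about the length of their
common side, so it is not clear what the intermediate models are. The second is that we
need a nearly linear bound on the effect of a strain, whereas box-crossing arguments
usually give only a small power. In the rest of this section we set up the intermediate
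models.

We measure distances in the $\ell_\infty$ metric. Let $B_r(x)$ be the closed square of
radius $r$ about $x$ and $S_r(x)$ its boundary, omitting $x$ if $x=0$. A point is
\emph{rational} if it lies in $\Q(i)$; rational lines, polygons and affine maps are
defined accordingly. Centres and radii of squares are rational unless the context
requires otherwise. Let $\LL$ be the union of all rational lines.

Following~\cite{SS}, identify a configuration with the set of quads that it crosses. A
scaling limit is then given by a probability measure $\mu$ on a compact metrizable space
whose points $\omega$ are closed sets of quads. Given a quad $Q$, extend its
parametrization to a homeomorphism of the plane, and let $Q^t$ be the slightly easier
quad corresponding to $[t,1-t]\times[-t,1+t]$. If $\omega_n\to\omega$, then $Q\in\omega$
if and only if each $Q^t$, $t>0$, lies in $\omega_n$ for all large $n$, and this holds if
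and only if each lies in $\omega_n$ for infinitely many $n$.

For $U$ open, let $\cF_U$ be the $\sigma$-algebra generated by the crossings of quads in
$U$. Disjoint sets give independent $\sigma$-algebras. Suppose that, as $r/R\to0$, an
annulus with radii $r$ and $R$ has a monochromatic crossing with probability $o(1)$, and
four crossings of alternating colours with probability $o(r/R)$. (We check this in
Section~\ref{sec_lemmas}.) Then Schramm and Smirnov~\cite{SS} prove the following.

\smallskip
(S1) Each crossing event is a continuity set for $\mu$, and its probability is continuous
in the quad.

(S2) If $\alpha$ is a finite union of segments, then $\cF_U=\cF_{U\setminus\alpha}$ up to
null sets.
\smallskip

It will be easier to work with curves than with quads. A \emph{network} is a set of
non-constant curves, called \emph{open}, with two properties. First, it is closed under
reversal, under taking subcurves, and under concatenation at points of $\LL$. Second, a
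curve is open if all its sufficiently short subcurves are. The network \emph{on} an open
set consists of the open curves lying in that set. Two points of $\LL$ are \emph{joined
in} $V$ if they are equal or are the ends of an open curve in $V$; this is an equivalence
relation.

Let $\cA_1(x;r,R)$ be the event that $S_r(x)$ is joined to $S_R(x)$ in the closed annulus
between them. Let $\cA_2(x;r,R)$ be the event that there are two points of $S_r(x)$ that
are joined in this annulus to $S_R(x)$, but not to each other.

\begin{lemma}\label{curves}
Let $\mu$ be a scaling limit of a model with the box-crossing property. One can assign a
network to $\mu$-almost every configuration, by a rule that commutes with rational
similarities, so that the network on $U$ is $\cF_U$-measurable, and a quad is crossed if
and only if it contains an open curve between its ends. Moreover, there are $C,\beta>0$
such that
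\begin{equation}\label{arms}
 \mu(\cA_j(x;r,R))\le C(r/R)^{j-1+2\beta},\qquad j=1,2.
\end{equation}
\end{lemma}

Our networks are all determined by countably many local events, and the events that we
consider are Borel or analytic in these; we shall not mention measurability again. From
now on $\mu$ is as in Theorem~\ref{thsub}, and we regard it as the law of a network.

A \emph{structure} is a function $\tau$ with values in $\{z\in\Q(i):|z|<1\}$ that is
constant on each cell of an arrangement of finitely many rational lines. It records that
the cell has been strained by the linear map $A_\tau:z\mapsto z+\tau\bar z$. A
\emph{chart} for $\tau$ on an open set $W$ is a rational piecewise affine embedding
$F:W\to\C$ with $\bar\partial F=\tau\,\partial F$. Two charts on a connected set differ
by a similarity. Hence the law $F^*\mu$ of the pulled-back network does not depend on the
chart. Every point other than a vertex of the arrangement has a neighbourhood with a
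chart. On going round a vertex, however, a chart may come back rotated and dilated. (Such
surfaces appear in the study of the Beltrami equation; see~\cite{Cheritat}.)

\begin{lemma}\label{patch}
For each structure $\tau$ there is a law $\mu_\tau$ on networks, with $\mu_0=\mu$, such
that the following hold.

(i) The networks on disjoint open sets are independent.

(ii) If $\alpha$ is a finite union of segments, then the network on $U$ is almost surely
a function of that on $U\setminus\alpha$.

(iii) If a rational piecewise affine homeomorphism $U\to U'$ takes charts for $\tau$ to
charts for $\tau'$, then it takes $\mu_\tau$ on $U$ to $\mu_{\tau'}$ on $U'$.
\end{lemma}

In particular, the law on $U$ depends only on the values of $\tau$ on $U$, and it equals
$F^*\mu$ if $F$ is a chart on $U$.

\section{Reduction to a single square}\label{sec_reduce}

The \emph{trace} of a network at $(x,r)$ consists of the network on the annulus
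$\intr B_{3r}(x)\setminus B_r(x)$, together with the information as to which points of
$S_{2r}(x)$ are joined in $B_{2r}(x)$. Suppose that $\tau$ and $\tau'$ differ only in
$B_{r/2}(x)$. Let $w$ be the difference between the laws of the trace under $\mu_{\tau'}$
and under $\mu_\tau$, and let $\|w\|\le2$ be its total variation norm.

We need two observations. First, let $d>4r$, let $V\supseteq B_d(x)$, and consider two
points of $\LL$ outside $\intr B_d(x)$. Whether they are joined in $V$ is determined by
the trace and the network off $B_r(x)$, since a curve makes only finitely many excursions
from $S_{2r}(x)$ to $B_r(x)$. Moreover, if they are joined in $V$ and $\cA_2(x;4r,d)$
fails, then they are joined in $V\setminus\intr B_{4r}(x)$. Indeed, the first and last
crossings of the annulus are then joined within it.

Second, suppose that $\Psi$ is determined by the trace and the network off $B_r(x)$, and
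that $|\Psi|\le 1_\cB$, where $\cB$ depends only on the network $Y$ off $B_{3r}(x)$. By
Lemma~\ref{patch}, $Y$ is independent of the trace and has the same law under both
measures, and $\Psi$ is the same function of $Y$ and the trace under both. Conditioning
on $Y$ gives
\begin{equation}\label{swap}
 |\mu_{\tau'}(\Psi)-\mu_\tau(\Psi)|\le\|w\|\,\mu_\tau(\cB).
\end{equation}

Consider the square grid that has $B_{r/2}(x)$ as a cell. We call $(\tau,\tau')$ a
\emph{move} at $(x,r)$ if the two structures differ only in this cell and, within
$B_{3r}(x)$, both are constant on the cells cut out by the grid and at most $20$ further
lines.

\begin{lemma}\label{lip}
There are $\delta_0,C>0$ such that every move with $|\tau|,|\tau'|\le\delta_0$ satisfies
$\|w\|\le C\sup|\tau-\tau'|$.
\end{lemma}

We postpone the proof, and first show that the lemma makes the heuristic argument work.

\begin{proof}[Proof that Lemma~\ref{lip} implies conformal invariance]
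Let $f$ be injective and holomorphic near the quads $Q_1,\dots,Q_k$. Take a square grid
of small rational mesh $s$, and cut each square along its rising diagonal. On the squares
that meet a fixed small neighbourhood $W$ of the quads, let $F$ be the map that is affine
on each triangle and takes at each vertex a rational value within $s^2$ of that of $f$.
Then $\partial F=f'+O(s)$ and $\bar\partial F=O(s)$, so $F$ is injective on $W$ for small
$s$. Put $\tau=\bar\partial F/\partial F$ on these squares and $\tau=0$ elsewhere. Then
$\mu_\tau=F^*\mu$ on $W$.

A \emph{hybrid} is a structure that equals $\tau$ on some set of grid squares and $0$
elsewhere. Two hybrids that differ in one square form a move, and by Lemma~\ref{lip} this
move has $\|w\|=O(s)$.

We use \emph{test events} of two kinds, defined by closed sets bounded by rational
polygons. The first kind is a finite intersection of events $[I,J;V]$, where $[I,J;V]$
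says that an open curve in the compact set $V$ meets both of the disjoint sets $I$ and
$J$. The second is defined like $\cA_2$, with disjoint sets $I$ and $J$ in place of the
inside and outside of the annulus. Both kinds of event grow when their defining sets
grow. Write $E^{+t}$ for the event obtained from $E$ by thickening each defining set
by $t$.

\begin{claim}\label{compare}
Given a test event $E_0$ and a constant $C_1$, there are $C_2,\gamma>0$ with the
following property. Let $E$ be a rational translate of the dilate of $E_0$ by a rational
factor $R\le1$, in which each pair of sets $I$, $J$ is at least $1200s$ apart. Suppose
that every hybrid $\sigma$ satisfies
\begin{equation}\label{hyb}
 \mu_\sigma(\cA_j(x;4s,d))\le C_1(s/d)^{j-1+\beta}
\end{equation}
for $j=1,2$, all $x$, and $4s<d\le R$. Then every hybrid $\sigma$ satisfies
\[
 \mu_\sigma(E)\le\mu(E^{+300s})+C_2s^\gamma.
\]
\end{claim}

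To prove this, divide the grid squares into $49$ classes according to their positions
modulo $7s$. Within a class, the \emph{windows} $B_{3s}(x)$ about the centres of the
squares are disjoint. We treat the classes in turn. For each class, first enlarge every
defining set of the current event by adding all windows of the class that meet it. Each
such window is now inside or outside each defining set. Then set $\sigma$ to $0$ on the
squares of the class, one at a time. At the end the structure is $0$, and the sets have
grown by at most $49\cdot6s<300s$.

Consider the step at the square with centre $x$, and let $E'$ be the current event. By
the first observation, $E'$ is determined by the trace at $(x,s)$ and the network off
$B_s(x)$. (If the window lies in a set $I$ or $J$, the parts of curves inside it are not
needed.) Let $E''$ be the same event, evaluated using only curves that avoid
$\intr B_{4s}(x)$. The step does not change the probability of $E''$. If $E'$ and $E''$
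differ, then $\cA_1(x;4s,cR)$ holds for some constant $c=c(E_0)>0$, since $B_{4s}(x)$
must be connected to both sets of a pair $I$, $J$. By the first observation,
$\cA_2(x;4s,d)$ also holds, for any $d$ such that $B_d(x)$ misses the boundaries of the
defining sets.

Put $n=R/s$. There are $O(n^2)$ relevant squares, of which $O(n)$ lie at distance about
$is$ from the original boundaries, for each $i$. Applying \eqref{swap} to
$1_{E'}-1_{E''}$ and using \eqref{hyb}, the total change in probability over all the
steps is at most
\[
 O(s)\,n\sum_{i\ge1}\min\{i^{-1-\beta},n^{-\beta}\}=O(sn^{1-\gamma})=O(s^\gamma),
\]
where $\gamma=\beta^2/(1+\beta)$. This proves the claim.

\medskip
Next we establish \eqref{hyb}, by induction on the scale. By \eqref{arms} we may fix an
integer $K\ge10$ such that, for $j=1,2$,
\[
 \mu(\cA_j(x;2r,Kr/2))\le\tfrac12(2K)^{-(j-1+\beta)}.
\]
Let $r_i=300s(2K)^i$. We show that if $s$ is small and $r_i\le1$, then
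\begin{equation}\label{ind}
 \mu_\sigma(\cA_j(x;r_i,Kr_i))\le(2K)^{-(j-1+\beta)}
\end{equation}
for all $\sigma$, $x$ and $j$. Suppose that this holds for all smaller $i$. The event
$\cA_j$ for an annulus implies the same event for each concentric sub-annulus. So, by
independence, \eqref{hyb} holds for $d\le r_i$, with $C_1$ depending only on $K$. Apply
Claim~\ref{compare} with $E_0=\cA_j(0;1,K)$ and $R=r_i$. The thickened event implies
$\cA_j(x;2r_i,Kr_i/2)$, and $C_2$ does not depend on $i$, so \eqref{ind} follows once $s$
is small enough. Thus \eqref{hyb} holds for all $d\le1$.

Finally, fix $t>0$. Let $E=\bigcap_l[I_l,J_l;V_l]$, where $V_l$, $I_l$ and $J_l$ are
neighbourhoods of $Q_l$ and of its two ends. Choose them so small that, for small $s$,
the event $E^{+300s}$ implies that each $Q_l^t$ is crossed. If a network crosses every
$fQ_l$, then for small $s$ its pull-back by $F$ lies in $E$. Hence
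\[
 \pi(fQ_1,\dots,fQ_k)\le\mu_\tau(E)\le\pi(Q_1^t,\dots,Q_k^t)+O(s^\gamma).
\]
Let $s\to0$ and then $t\to0$. The same argument for $f^{-1}$ gives the reverse inequality.
\end{proof}

\section{The proofs of Lemmas~\ref{curves} and~\ref{patch}}\label{sec_lemmas}

We begin with the arm estimates for the discrete model. Let $\alpha_1(r,R)$ be the
supremum over $x$ of the probability of a monochromatic path from $S_r(x)$ to $S_R(x)$.
Define $\alpha_4(r,R)$ similarly for four paths of alternating colours. Throughout, $r$
is larger than some constant. By box-crossing and Harris's inequality, an annulus with
radii $r$ and $2r$ contains a circuit of a given colour with probability bounded below.
Hence $\alpha_1(r,R)\le C(r/R)^{4\beta}$ for some $\beta>0$. We claim that
\begin{equation}\label{four}
 \alpha_4(r,R)\le C(r/R)^{1+2\beta}.
\end{equation}
For particular lattices this is known; we adapt the argument of
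Garban~\cite[Appendix B]{SS} and of van den Berg and Nolin~\cite{BN}.

Let $R\ge100r$, and let $N$ be the number of open clusters of $B_{3R}$ that meet both
$S_{2R}$ and $S_{3R}$. By the van den Berg--Kesten (BK) inequality, $\E N^2=O(1)$. Choose
of order $(R/r)^2$ points $x_j\in B_R$, at least $10r$ apart and differing by periods of
the model. Let $O_j$ and $C_j$ be the events that $B_{2r}(x_j)\setminus B_r(x_j)$
contains an open, respectively closed, circuit round $x_j$, and put
$Y_j=1_{C_j}/\Prb(C_j)-1_{O_j}/\Prb(O_j)$.

By Harris's inequality, we can realize conditioning on $O_j$ by opening tiles that meet
the $j$th annulus, and conditioning on $C_j$ by closing such tiles. Now $N$ is a
decreasing function of these tiles. If there are four alternating arms from $B_r(x_j)$ to
$S_{3R}$, then the open circuit joins the two open arms, while the closed circuit and the
closed arms separate them. Thus $\E(NY_j)$ is at least the probability of these four arms.

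Determine $N$ by exploring the open clusters of $S_{3R}$, revealing all tiles of the
$j$th annulus as soon as one is needed. Let $V_j$ be the event that they are revealed.
Then $\E(NY_j)=\E(NY_j1_{V_j})$, and the variables $Y_j1_{V_j}$ are bounded and
orthogonal. So, by the Cauchy--Schwarz inequality,
\[
 \sum_j\E(NY_j)\le C\Big(\sum_j\Prb(V_j)\Big)^{1/2}\le C'\,(R/r)\,(r/R)^{2\beta},
\]
which gives \eqref{four}. In particular, (S1) and (S2) apply.

\begin{proof}[Proof of Lemma~\ref{curves}]
Let $\omega_n$ be the rescaled discrete configurations. By the BK inequality, the maximum
number of disjoint open paths of diameter at least $d$ in a bounded region is tight. By
\eqref{four}, the limiting probability that some point of a given segment has four
alternating arms from distance $\eps$ to distance $d$ is $O(\eps^{2\beta})$. Pass to a
subsequence, and apply Skorokhod's theorem to $\omega_n$ together with countably many of
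these counts and indicators. Then almost surely $\omega_n\to\omega$, and the following
hold.

\smallskip
(T) Any bounded sequence of self-avoiding open paths $\gamma_n$ of $\omega_n$ is
precompact in the uniform metric, up to reparametrization. (For each $d$, they can be cut
into boundedly many pieces of diameter at most $d$; compare~\cite{AB}.)

(J) For each rational segment and $d>0$ there is an $\eps>0$ such that, for all large
$n$, any two open paths of diameter at least $3d$ that pass within $\eps$ of one point of
the segment are connected within distance $d$ of that point.
\smallskip

A \emph{link} is a rational convex polygon $P$ with two distinct boundary points, such
that $\omega$ contains every quad with image $P$ whose ends are neighbourhoods of these
points in $\partial P$. For $U$ open and distinct $x,y\in U\cap\LL$, consider three
statements. Each says that there is a compact $K\subset U$ such that, for every $\eps>0$,
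the squares $B_\eps(x)$ and $B_\eps(y)$ are connected within $K$

(a) by an open path of $\omega_n$, for infinitely many $n$;

(b) by an open path of $\omega_n$, for all large $n$;

(c) by a finite chain of links.

\noindent
We show that they are equivalent. Clearly (b) implies (a). For all large $n$, a link
gives an open path within $o(1)$ of $P$ that ends within $o(1)$ of its two points. By
(J), the paths for consecutive links are connected near their common point. So (c)
implies (b).

Assume (a). By (T), the paths have a limit curve $\gamma:[0,1]\to K$ from $x$ to $y$. Any
subcurve of $\gamma$ that lies in a rational convex polygon and joins distinct boundary
points gives a link. Cover $\gamma$ by the interiors of finitely many tiny rational
squares, no two of which have collinear sides. For each time, choose a square containing
the corresponding point in its interior, and take the maximal interval about this time
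during which $\gamma$ stays in the square. Choose a minimal finite subcover $[a_i,b_i]$,
$1\le i\le m$, of $[0,1]$, so that $a_i<a_{i+1}\le b_i<b_{i+1}$. Consecutive terms of
\[
 \gamma(b_1),\ \gamma(a_2),\ \gamma(b_2),\ \gamma(a_3),\ \dots,\ \gamma(a_m)
\]
are equal or form a link, the polygon being a square or the intersection of two squares.
This proves (c).

Write $x\sim_Uy$ if $x=y$ or these statements hold. By (c), the relation is
$\cF_U$-measurable and commutes with rational similarities. By (b) and (J), it is
transitive. Call a curve open if $x\sim_Uy$ whenever it has a subcurve in $U$ with ends
$x,y\in\LL$. Since any curve can be cut into small pieces at points of $\LL$, this
defines a network. Limits of open paths are open by (a), and open curves are approximated
by open paths by (b). This gives the statement about quads, and shows that $x\sim_Uy$ if
and only if $x$ and $y$ are joined in $U$.

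If $\cA_1(x;r,R)$ holds, then for large $n$ the annulus with radii $2r$ and $R/2$ has an
open crossing. If $\cA_2(x;r,R)$ holds, then by (b) it has two such crossings, and by (a)
they are not connected within it for large $n$. So there are four alternating arms, and
\eqref{arms} follows.
\end{proof}

By \eqref{arms}, almost surely no rational point lies on an open curve.

\begin{proof}[Proof of Lemma~\ref{patch}]
On the open cells of the arrangement take independent networks with laws $A_\tau^*\mu$.
For each open edge $e$, let $U_e$ be the union of $e$ and its two cells. This set has a
chart $F_e$. Under $F_e^*\mu$ the networks on the two cells are independent, have the
laws just specified, and by (S2) determine the network on $U_e$. Use this function to
define a network on each $U_e$. Declare a curve open if it avoids the vertices and each
sufficiently short subcurve is open in some $U_e$. Let $\mu_\tau$ be the resulting law.

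Since openness is a local property, (ii) follows from (S2) in the charts. By (ii), the
network on $U$ is determined by the networks on the intersections of $U$ with the cells,
and (i) follows.

For (iii), and for $\mu_0=\mu$, it is enough to show that a law on $U$ is determined by
three properties: it satisfies (i); off a finite set of rational points it is locally
$F^*\mu$ for charts $F$; and no open curve meets a rational point. Given two such laws,
remove both finite sets from $U$. Tile what remains by rational squares, locally
finitely, so finely that each square together with its neighbours lies in a chart in
which both laws are $F^*\mu$. The networks on the open squares are independent, with the
same laws in the two cases. By (S2), the network near any square is the same function of
these in the two cases. So the laws agree.
\end{proof}

\section{The proof of Lemma~\ref{lip}}\label{sec_lip}

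We shall show that repeating a small strain $n$ times has roughly $n$ times the effect of
applying it once. Since no effect can exceed $2$, the linear bound follows. The same
device is used to show that continuous representations of Lie groups are smooth. Here it
requires only a qualitative continuity statement, which we prove first.

\subsection{Nearly flat structures}

Call a sequence of structures $\tau_k$ \emph{nearly flat} if they are defined by a
bounded number of lines and $\sup|\tau_k|\to0$. The arrangements are allowed to degenerate.

\begin{lemma}\label{flat}
Let $(\tau_k)$ and $(\tau_k')$ be nearly flat.

(i) If $R>4r$, then for $j=1,2$ we have
\[
 \limsup_k\mu_{\tau_k}(\cA_j(x;r,R))\le\mu(\cA_j(x;2r,R/2)).
\]

(ii) Let $B_{100r}(x)\subset B_1$ and $V=B_2\setminus\intr B_{4r}(x)$. Suppose that
$\tau_k=\tau_k'$ on $O=\intr B_{50r}(x)\cup(\C\setminus B_1)$. Then the two networks can
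be coupled so that they agree on $O$ and, with probability tending to $1$, the same pairs
of points of $\partial V$ are joined in $V$ in both.
\end{lemma}

\begin{proof}
We work in a fixed bounded region. We may pass to subsequences, so assume that the
vertices of the arrangements accumulate only at a finite set $Z$. On a square at positive
distance from $Z$ the lines do not meet when $k$ is large, so there are charts on the
square that tend uniformly to the identity. Hence, by \eqref{arms}, if $\Gamma$ is a
finite union of rational segments missing $Z$ and $d>0$, then as $\eps\to0$,
\begin{equation}\label{line}
 \limsup_k\mu_{\tau_k}\big(\cA_2(y;\eps,d)\hbox{ holds for some rational }y\in\Gamma\big)
 =O(\eps^{2\beta}).
\end{equation}
The same holds for $\tau_k'$. Off this event, two open curves of diameter at least $3d$
that pass within $\eps/2$ of one point of $\Gamma$ are joined near that point.

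Say that a curve \emph{$\eps$-shadows} another if their Hausdorff distance, and the
distances between corresponding ends, are at most $\eps$. Let $O$ be as in (ii), or
empty. We shall construct couplings $(\omega,\omega')$, agreeing on $O$, such that for
each $\eps>0$ the following holds with probability tending to $1$.

\smallskip
($*$) Every open curve of diameter at least $\eps$ in either network is $\eps$-shadowed
by an open curve in the other.
\smallskip

Fix $\eta>0$, and for now consider only curves at distance at least $\eta$ from $Z$. Tile
the plane by rational squares much smaller than $\eta$, with $\partial O$ contained in
the tile boundaries. Couple the networks independently on the different open tiles, as
follows. In $O$, make them equal. On any other tile at distance at least $\eta/4$ from
$Z$, pull back a single sample of $\mu$ by the two charts. On the remaining tiles use any
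coupling. By Lemma~\ref{patch}, this couples the whole networks, and they agree on $O$.

Call an event $[I,J;W]^{+t}$, with $t>0$ real, \emph{regular} if its $\mu$-probability is
continuous in $t$ at this value. By monotonicity, this excludes only countably many $t$,
so the regular events located in $U$ generate $\cF_U$. If a sample of $\mu$ is moved by
maps tending uniformly to the identity, then a given regular event is unaffected with
probability tending to $1$. Thus $\omega$ and $\omega'$ agree, with probability tending
to $1$, on any regular event located within a tile away from $Z$.

The same holds for a regular event $E$ located in any small square at distance at least
$\eta/2$ from $Z$. Indeed, by (S2), $E$ can be approximated arbitrarily well under $\mu$
by a Boolean combination of regular events located within tiles. Using the charts on the
square, the errors of this approximation under $\mu_{\tau_k}$ and $\mu_{\tau'_k}$ tend to
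the error under $\mu$.

Take a grid of mesh $\rho$, much smaller than $\eps$ and $\eta$, and cover its lines by
squares $I$ of radius $\eps'$, much smaller than $\rho$. Given an open curve of $\omega$,
let $x_0$ be its first point on the grid lines, and let $x_{i+1}$ be the first later
point on these lines at distance at least $\rho$ from $x_i$. The piece between $x_i$ and
$x_{i+1}$ witnesses one of finitely many events $[I,I';W]$, where $W$ is a square of
radius $4\rho$. Thicken these events by less than $\eps'$ to make them regular. With
probability tending to $1$, those that hold in $\omega$ also hold in $\omega'$. By
\eqref{line}, outside an event whose probability is small when $\eps'$ is, the resulting
curves of $\omega'$ are joined near each $x_i$. Together they give the required shadow.
The same argument applies with $\omega$ and $\omega'$ exchanged.

Apply what we have just proved with one structure equal to $0$ and $O$ empty. By
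\eqref{arms}, for small fixed $\eps$ the limiting probability that an open curve runs
from distance $2\eta$ to distance $\eps/4$ from a point of $Z$ is $O(\eta^{2\beta})$.
Letting $\eta\to0$ slowly with $k$, we obtain ($*$).

\medskip
For (i), take $\tau_k'=0$ and $O$ empty. The case $j=1$ is immediate from ($*$). For
$j=2$, choose $\Gamma=S_a(x)$ missing $Z$, with $r<a<2r$. Suppose that
$\omega\in\cA_2(x;r,R)$. Its two crossings have subcurves that cross from points
$y_1,y_2\in\Gamma$ to $S_{2R/3}(x)$. If $\omega'\notin\cA_2(x;2r,R/2)$, then the shadows
of these subcurves are joined. This gives an open curve of $\omega'$ from near $y_1$ to
near $y_2$, with diameter at least about $2r-a$. Its shadow in $\omega$ lies in the
original annulus. By \eqref{line}, outside an event of small probability this shadow
joins the two crossings, which is a contradiction.

For (ii), choose $\Gamma=S_a(x)\cup S_b$ missing $Z$, with $a$ close to $20r$ and $b$
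close to $3/2$. Consider an open curve of $\omega$ in $V$ with ends on $\partial V$. It
has finitely many excursions from $\Gamma$ that leave $O$. The rest of the curve is open
in $\omega'$, as are initial and final parts of each excursion whose diameters are
bounded below. Replace each excursion by its shadow in $\omega'$, and attach the ends
using \eqref{line}. This joins the same two points in $\omega'$, and the converse follows
by symmetry.
\end{proof}

\subsection{Repeating a move}

\begin{proof}[Proof of Lemma~\ref{lip}]
By Lemma~\ref{patch}(iii) it suffices to consider moves at $(0,1)$. Write $S=B_{1/2}$.
The \emph{strain} of a move $(\tau,\tau')$ is the function
\[
 \eta=\frac{\tau'-\tau}{1-\bar\tau\tau'},
\]
so that on each cell $A_{\tau'}$ equals $A_\eta A_\tau$ up to a similarity. The
\emph{reference move} $(\rho,\rho')$ has $\rho=0$ and $\rho'=\eta$ on $S$, and
$\rho=\rho'=\tau$ elsewhere. Let $w$ and $w^\circ$ be the signed measures of the move and
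of its reference move. The values of the structures outside $B_3$ are irrelevant to
these, and we take them to be $0$.

For $\delta\le\delta_0$, let $D=D(\delta_0,\delta)\le2$ be the supremum of $\|w\|$ over
all moves with $|\tau|,|\tau'|\le\delta_0$ and $|\eta|\le\delta$. We call these moves,
and their rescalings, \emph{admissible}.

\begin{claim}\label{same}
If $\delta_0$ is small enough, then for all $\delta\le\delta_0$, every admissible move
satisfies $\|w-w^\circ\|\le D/4$.
\end{claim}

Suppose not, and take a sequence of counterexamples with $\delta_0\to0$. All limits below
are along this sequence. Fix a large integer $L$, put $r=1/L$, and divide $S$ into $L^2$
squares of side $r$. Call such a square \emph{deep} if it is at distance more than $100r$
from $\partial S$ and from the at most $20$ further lines of the move. Passing to a
subsequence, we may assume that the deep squares are a fixed list $T_1,\dots,T_N$, with
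centres $x_1,\dots,x_N$.

Near $T_i$ the function $\tau$ has a constant value $\sigma_i$. Put
$\widetilde T_i=A_{\sigma_i}^{-1}T_i$. These parallelograms are within $o(1)$ of the
$T_i$, and have disjoint interiors. Let $\tau^i$ equal $\tau'$ on
$\widetilde T_1\cup\dots\cup\widetilde T_i$ and $\tau$ elsewhere. Let $\rho^i$ equal
$\rho'$ on $T_1\cup\dots\cup T_i$ and $\rho$ elsewhere. Since $L$ is fixed, all the
structures in this proof form nearly flat sequences. Let $\Phi$ be any function of the
trace at $(0,1)$ with $|\Phi|\le1$.

First we compare the steps $\tau^{i-1}\to\tau^i$ and $\rho^{i-1}\to\rho^i$. Interpolating
on a fixed triangulation, take a rational piecewise affine homeomorphism of the plane
that equals $A_{\sigma_i}$ on $B_{60r}(x_i)$, is the identity off $B_{70r}(x_i)$, and has
derivative tending uniformly to the identity. It does not change the trace at $(0,1)$.
Let $\hat\tau^{i-1}$ and $\hat\tau^i$ be the images of $\tau^{i-1}$ and $\tau^i$ under
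this map. By the definitions of $\eta$ and of the $\widetilde T_j$, they agree with
$\rho^{i-1}$ and $\rho^i$, respectively, both on $B_{50r}(x_i)$ and off $B_1$. In
particular, the two steps now give the \emph{same} signed measure $w_i$ on traces at
$(x_i,r)$. Since $(\rho^{i-1},\rho^i)$ is an admissible move there, $\|w_i\|\le D$.

Couple $\mu_{\hat\tau^i}$ and $\mu_{\rho^i}$ by Lemma~\ref{flat}(ii), and let $Y$ be the
resulting pair of networks off $B_{3r}(x_i)$. Complete both networks using a common
network on $\intr B_{3r}(x_i)$, independent of $Y$, with the law either before or after
the step. Outside an event of probability $o(1)$ that depends only on $Y$, the two
completed networks have the same trace at $(0,1)$. The difference between their values of
$\Phi$ is a function of $Y$ and the trace at $(x_i,r)$. So, as in \eqref{swap},
\begin{equation}\label{deep}
 \big|(\mu_{\tau^i}-\mu_{\tau^{i-1}})(\Phi)-(\mu_{\rho^i}-\mu_{\rho^{i-1}})(\Phi)\big|
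 \le o(1)D,
\end{equation}
uniformly in $\Phi$.

It remains to pass from $\tau^N$ to $\tau'$, and from $\rho^N$ to $\rho'$. We do this one
undistorted square of side $r$ at a time. Only $O(L)$ squares need changing, namely some
of those within $103r$ of $\partial S$ or of the further lines.

Each such step is an admissible move. Indeed, no new values or strains appear, and the
fine grid contains the lines of the unit grid. Let $x$ be the centre of the square. If
$B_{3r}(x)$ meets no $\widetilde T_j$, then the only further lines needed in it are the
original ones. If it does meet some $\widetilde T_j$, then it meets none of the original
further lines, and at most $20$ lines of the distorted grid.

By the first observation in Section~\ref{sec_reduce}, ignoring the curves that enter
$\intr B_{4r}(x)$ changes $\Phi$ only if $\cA_2(x;4r,1/4)$ holds. By
Lemma~\ref{flat}(i) and \eqref{arms}, this event has probability at most
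$CL^{-1-2\beta}+o(1)$. Applying \eqref{swap} to each of the $O(L)$ steps, and adding the
bounds \eqref{deep}, we obtain
\[
 \|w-w^\circ\|\le\big(C'L^{-2\beta}+o(1)\big)D,
\]
where $C'$ does not depend on $L$. For large $L$ this is a contradiction, so
Claim~\ref{same} holds.

\medskip
Fix $\delta_0\le1/2$ as in the claim. Take an admissible move with strain $\eta$, and let
$n=\lfloor\delta_0/\delta\rfloor$. For $0\le j\le n$, let $\rho_j$ be the structure that
equals $\tau$ off $S$ and corresponds to the linear map $A_\eta^j$ on each cell of $S$.
On $S$ we have
\[
 |\rho_j|=\tanh(j\operatorname{artanh}|\eta|)\le j\delta\le\delta_0.
\]
So each pair $(\rho_j,\rho_{j+1})$ is an admissible move, and all of them have the same
reference move $(\rho,\rho')$. Their signed measures add up to a difference of two
probability measures. By Claim~\ref{same}, it follows that $n\|w^\circ\|\le2+nD/4$. Using
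the claim once more,
\[
 \|w\|\le 2/n+D/2.
\]
Taking the supremum over admissible moves gives $D\le4/n\le8\delta/\delta_0$. Since
$|\eta|\le2|\tau'-\tau|$, and the bound $\|w\|\le2$ suffices when $\sup|\eta|>\delta_0$,
the lemma follows.
\end{proof}

\section{Cardy's formula}\label{sec_cardy}

By conformal invariance and (S1), we now know that $\pi(Q)=h(u)$ for some continuous
function $h$, with $u$ as in \eqref{cardy}. Box-crossing gives $h(0+)=0$ and $h(1-)=1$.
The idea that this determines $h$ is due to Schramm~\cite{Schramm}; see
also~\cite{SmirnovICM}. We give a direct version that assumes no smoothness of $h$ and no
symmetry between the colours. First we need to allow rough boundaries.

\begin{lemma}\label{rough}
Let $D_n$ be uniformly bounded Jordan domains made of tiles of $\omega_n$. Suppose that
conformal maps $f_n$ from the unit disc onto $D_n$ converge locally uniformly to a
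conformal map, and that the preimages of four marked boundary points converge to distinct
points, with cross-ratio $u$. Then the crossing probabilities converge to $h(u)$.
\end{lemma}

\begin{proof}
Transplant $D_n$ and its tiles to $[0,1]^2$, by the conformal map onto a rectangle that
takes the marked points to the corners, followed by a stretch. We use two standard facts
about conformal maps~\cite{Pommerenke}. By Wolff's lemma, each $B_\eps(z)\cap[0,1]^2$ is
enclosed by a nearby circuit or crosscut whose image in $D_n$ has length tending to $0$
with $\eps$, uniformly in $n$ and $z$. By Beurling's estimate, a curve of diameter at
least $d$ in the square has diameter at least $c(d)>0$ in $D_n$. The bound on $\alpha_1$
therefore gives
\begin{equation}\label{tiny}
 \lim_{\eps\to0}\limsup_n\sup_z\Prb\big(\hbox{a monochromatic path joins $S_\eps(z)$ to
 $S_d(z)$}\big)=0.
\end{equation}

We now use the lowest-crossing argument of~\cite[Appendix A]{SS}. Suppose that a large
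subrectangle is crossed from left to right, but is no longer crossed when its right side
is moved outwards by $\eps$. Then a closed path runs from the top to within $2\eps$ of
the end of the lowest open crossing, staying above that crossing. Given the lowest
crossing, the tiles above it are unexamined. So, by \eqref{tiny}, this is unlikely unless
the crossing ends near the top corner, which is itself unlikely by \eqref{tiny}.

The same argument applies to the left side and, with the colours exchanged, to the top
and bottom. Hence the crossing probabilities of $[0,1]^2$ and $[\eps,1-\eps]^2$ are close
for small $\eps$ and large $n$. The images of the latter square in $D_n$ converge
uniformly to a fixed quad. The result follows from (S1) and the continuity of $h$.
\end{proof}

\begin{proof}[Proof of Cardy's formula]
Approximate a disc by unions of tiles, and use as coordinates convergent conformal maps
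of these domains onto the upper half-plane. Colour the negative axis open and the
positive axis closed. Reveal the tiles along the interface from $0$ until it reaches the
unit semicircle. Map the unbounded unexamined component onto the upper half-plane by
\[
 g(\zeta)=\zeta+2T/\zeta+O(\zeta^{-2}),
\]
and let $W$ be the image of the tip of the interface. The quantities $W$ and $T$, and the
implicit constant, are uniformly bounded. Pass to a subsequence along which $(g,W)$
converges in law. By box-crossing, with probability bounded below the interface is
confined between an open and a closed path leading to the top of the semicircle. So
$\E T>0$ in the limit.

For $x<0<y<z$, let $G(x,y,z)=h(u)$ be the limiting probability of a crossing from $[x,0]$
to $[y,z]$. Here
\[
 u=\frac{c-b}{a-b},\qquad (a,b,c)=(1/x,1/y,1/z).
\]
Multiply the three points by a large factor $R$, condition on the exploration, and apply
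Lemma~\ref{rough}. This gives $G(x,y,z)=\E\,G(g_R(x),g_R(y),g_R(z))$, where
\[
 g_R(x)=\frac{g(Rx)-W}{R}=x-\frac WR+\frac{2T}{R^2x}+O(R^{-3}).
\]
The expansion holds, with all derivatives, uniformly on compact sets avoiding $0$. So we
may integrate against a smooth test function, change variables, and expand in powers of
$1/R$. Writing $\partial=\partial_x+\partial_y+\partial_z$, we obtain
$\E(W)\,\partial G=0$ and
\[
 \frac\kappa2\,\partial^2G+2\Big(\frac{\partial_x}x+\frac{\partial_y}y
 +\frac{\partial_z}z\Big)G=0,\qquad\kappa=\frac{\E(W^2)}{\E T},
\]
in the sense of distributions.

Put $v=u(c-a)$, which is non-zero. Direct calculation gives $\partial u=-v$,
$\partial^2u=2cv$, and
\[
 \Big(\frac{\partial_x}x+\frac{\partial_y}y+\frac{\partial_z}z\Big)u
 =-(a+b+c)v=\frac{1-2u}{u(1-u)}\,v^2-3cv.
\]
The equation therefore becomes
\[
 v\Big(\frac\kappa2\,h''+\frac{2(1-2u)}{u(1-u)}\,h'\Big)+(\kappa-6)\,c\,h'=0.
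\]
Adding the same constant to $a$, $b$ and $c$ changes $c$ but not $u$ or $v$. Since $h$ is
not constant, it follows that $\kappa=6$, and then that $h'$ is a multiple of
$(u(1-u))^{-2/3}$. With the boundary values of $h$, this is \eqref{cardy}. The proof of
Theorem~\ref{thsub}, and hence of Theorem~\ref{thmain}, is complete.
\end{proof}

\section{Other models}\label{sec_further}

The proof of conformal invariance refers to the lattice only through
Lemma~\ref{curves} and (S2). It applies to any random network whose law is invariant
under similarities, which is independent on disjoint open sets, and which satisfies (S2)
and \eqref{arms}.

We expect these properties, apart from the symmetry, to hold for the scaling limits of
monotone enhancements whose rules depend on the configuration, and for those of Gilbert's
disc model. We have not checked (S2) or Section~\ref{sec_cardy} in those settings. The
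disc model is of particular interest because it is exactly invariant under rotations, so
that only the existence of the limit would be at issue.

For lattices, what remains of Conjecture~\ref{cmain} is assertion (i). Our argument gives
no information about it: the two symmetries are needed even to define the intermediate
models of Lemma~\ref{patch}.

\end{document}
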